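\documentclass{amsart}
\usepackage{amssymb, hyperref, enumitem}
\newtheorem{iThm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[thm]
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\epsilon}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\cst}{\mathrm{C}^*}

\begin{document}

\title{The lifting property in nonseparable \cstar-algebras}
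\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The full \cstar-algebra of the free group on $\kappa$ generators has the lifting property if and only if $\kappa\leq\aleph_1$. This settles a problem raised by Ozawa in 2004. We also prove that no \cstar-algebra of density character greater than $\aleph_1$ has the lifting property, and that no nonseparable nuclear \cstar-algebra has it.
\end{abstract}

\maketitle

\section*{Introduction}

A $^*$-homomorphism into a quotient \cstar-algebra can rarely be lifted to a $^*$-homomorphism, but a completely positive lift is often an adequate substitute. Following Kirchberg \cite{Kir93}, a unital \cstar-algebra $A$ has the \emph{lifting property} (LP) if every unital completely positive (u.c.p.) map from $A$ into a quotient $D/J$ of a unital \cstar-algebra $D$ lifts to a u.c.p.\ map from $A$ into $D$. There are two basic sources of examples. Separable nuclear \cstar-algebras have the LP by the Choi--Effros theorem \cite{CE}, and full \cstar-algebras of countable free groups have it by a theorem of Kirchberg (\cite{Kir94}, see also \cite[Theorem~13.1.3]{BO}).

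Both theorems carry a countability assumption, and it has been unclear how much of it is needed. Let $\bbF_\kappa$ be the free group on $\kappa$ generators. For every $\kappa$, u.c.p.\ maps on $\cst(\bbF_\kappa)$ can be lifted on finite-dimensional operator systems. Ozawa suspected that the LP itself fails for uncountable $\kappa$ (\cite[\S 3]{Oz}). Gould \cite{Gould} recently proved that $\cst(G)$ fails the LP whenever $G$ has an uncountable abelian subgroup. This does not apply to free groups, and Ozawa's problem is recorded as open in that paper. We show that the suspicion is correct for every uncountable cardinal except the first.

\begin{iThm}\label{T.main}
\leavevmode
\begin{enumerate}
\item The algebra $\cst(\bbF_\kappa)$ has the LP if and only if $\kappa\leq\aleph_1$.
\item Every \cstar-algebra with the LP has density character at most $\aleph_1$.
\item Every exact \cstar-algebra with the LP is separable. In particular, a nuclear \cstar-algebra has the LP if and only if it is separable.
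\end{enumerate}
\end{iThm}

\begin{proof}
Clause (1) is Corollary~\ref{C.free} and clause (2) is Theorem~\ref{T.density}. Clause (3) follows from Theorem~\ref{T.exact} and the Choi--Effros theorem.
\end{proof}

We also determine which free products of separable \cstar-algebras have the LP (Theorem~\ref{T.free}), and we characterize the LP of an arbitrary \cstar-algebra in terms of its separable subalgebras (Theorem~\ref{T.char}). The assertion that $\cst(\bbF_{2^{\aleph_0}})$ has the LP turns out to be equivalent to the Continuum Hypothesis (Corollary~\ref{C.CH}).

The strategy has a parallel in the work of Eagle, Farah, Kirchberg and Vignati \cite{EFKV}. They recast quantifier elimination as an extension property for maps defined on finitely generated subalgebras, and then play this property against maps that agree on a small subalgebra but behave differently outside of it. Their final obstruction is supplied by the matrix models of free groups constructed in \cite{HT}. We recast the LP as an extension property for finite amounts of data and treat it in a similar way. The same matrix models give clause (3), while for free products the relevant extension property is true and gives the positive half of clause (1).

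The threshold $\aleph_1$ has a commutative precedent. Ditor and Haydon \cite{DH} proved that the space of probability measures on a compact space $X$ is an absolute retract if and only if $X$ is a Dugundji space of weight at most $\aleph_1$. This implies clause (2) for commutative algebras. Our use of dependence on few coordinates, and of transfinite chains with open restriction maps, is modelled on \cite{DH} and \cite{Haydon}.

Two tests for the LP are proved in Section~\ref{S.tests}. The first is applied in Section~\ref{S.nonsep} to obtain the negative results, and the second is applied to free products in Section~\ref{S.free}. Section~\ref{S.char} contains the characterization and some consequences.

A nonunital algebra has the LP, by definition, if its unitization does. Unitization does not affect exactness or an infinite density character, so from now on all \cstar-algebras, subalgebras and $^*$-homomorphisms are unital. Free products are full and amalgamated over the unit, and $\otimes$ denotes the minimal tensor product. All results are theorems of ZFC.

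\section{Tests for the lifting property}\label{S.tests}

In this section we reformulate the LP as an extension property, and we give a condition under which a lift can be built along a chain of subalgebras. General references are \cite{BO} for completely positive maps and \cite{Lance} for Hilbert modules.

\begin{defn}
Let $\Lambda_A$ denote the set of self-adjoint contractions in a \cstar-algebra $A$. A \emph{$D$-valued assignment on $A$} is an arbitrary function $x\colon\Lambda_A\to\Lambda_D$.
\end{defn}

A u.c.p.\ map $A\to D$ is determined by its restriction to $\Lambda_A$, and we identify it with this assignment. The first test says that the LP allows one to repair an arbitrary assignment, and that each value of the repaired map is nearly determined by finitely many of the given values.

\begin{prop}\label{P.test}
For a \cstar-algebra $A$ the following are equivalent.
\begin{enumerate}
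\item $A$ has the LP.
\item To every \cstar-algebra $D$ and every $D$-valued assignment $x$ on $A$ one can associate a u.c.p.\ map $r(x)\colon A\to D$ so that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\phi\colon A\to D$ is u.c.p., then $r(\phi)=\phi$.
\item If $\pi\colon D\to D'$ is a $^*$-homomorphism, then $r(\pi\circ x)=\pi\circ r(x)$.
\item For all $a\in A$ and $\e>0$ there are a finite $F\subseteq\Lambda_A$ and $\eta>0$ such that, for every $D$ and all $D$-valued assignments $x$ and $y$,
\[
\max_{b\in F}\norm{x(b)-y(b)}<\eta\quad\text{implies}\quad\norm{r(x)(a)-r(y)(a)}<\e.
\]
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
Assume (1). Let $\cC$ be the universal \cstar-algebra generated by self-adjoint contractions $z_b$, for $b\in\Lambda_A$. Each $D$-valued assignment $x$ determines a $^*$-homomorphism $\pi_x\colon\cC\to D$ such that $\pi_x(z_b)=x(b)$. Let $J$ be the intersection of the ideals $\ker\pi_\phi$, where $\phi$ ranges over all u.c.p.\ maps defined on $A$. These ideals form a set, so by taking a direct product we obtain one u.c.p.\ map $\phi_0$ with $\ker\pi_{\phi_0}=J$. The range of $\pi_{\phi_0}$ is isomorphic to $\cC/J$ and includes $\phi_0(A)$. Hence there is a u.c.p.\ map $A\to\cC/J$ sending each $b\in\Lambda_A$ to $z_b+J$. Let $s\colon A\to\cC$ be a u.c.p.\ lift of it, and put
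\[
r(x)=\pi_x\circ s.
\]
If $\phi$ is u.c.p., then $\pi_\phi$ vanishes on $s(b)-z_b\in J$ for all $b\in\Lambda_A$, and this gives (a). Clause (b) holds because $\pi_{\pi\circ x}=\pi\circ\pi_x$. For (c), approximate $s(a)$ within $\e/3$ by a polynomial in finitely many generators $z_b$. Such a polynomial is Lipschitz on tuples of contractions, with a constant independent of $D$.

Now assume (2). Let $q\colon D\to D/J$ be a quotient map and let $\theta\colon A\to D/J$ be u.c.p. For each $b\in\Lambda_A$ choose a self-adjoint contraction $x(b)$ lifting $\theta(b)$. Then $q\circ r(x)=r(\theta)=\theta$ by (b) and (a).
\end{proof}

We refer to $r$ as a \emph{retraction} for $A$, and to a pair $(F,\eta)$ as in (c) as a \emph{modulus} for $(a,\e)$.

The second test is based on the following extension property. It plays the role that the property $(\star)$ plays in \cite[\S 1]{EFKV}.

\begin{defn}\label{D.open}
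An inclusion $A\subseteq B$ is \emph{open} if for every finite $G\subseteq B$ and every $\e>0$ there are a finite $F\subseteq A$ and $\delta>0$ with the following property. Whenever $D$ is a \cstar-algebra, and $\Psi\colon B\to D$ and $\psi\colon A\to D$ are u.c.p.\ maps with $\norm{\Psi(a)-\psi(a)}<\delta$ for $a\in F$, the map $\psi$ has a u.c.p.\ extension $\Psi'\colon B\to D$ with $\norm{\Psi'(b)-\Psi(b)}<\e$ for $b\in G$.
\end{defn}

The next proof combines the patching of lifts by quasicentral approximate units, due to Arveson \cite{Arv}, with the successive approximation familiar from Michael's selection theorem \cite{Michael}.

\begin{lem}\label{L.relative}
Suppose that $A\subseteq B$ is open and that $B$ is separable and has the LP. If $\theta\colon B\to D/J$ is u.c.p., then every u.c.p.\ lift $\psi\colon A\to D$ of $\theta|_A$ extends to a u.c.p.\ lift of $\theta$.
\end{lem}

\begin{proof}
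We first check that $\psi$ has some u.c.p.\ extension to $B$. Fix a state $\omega$ of $B$ and let $\psi_t(a)=(1-t)\omega(a)1+t\psi(a)$ for $t\in[0,1]$. The map $\psi_0$ has an extension. By Definition~\ref{D.open} with $G=\emptyset$, there is $h>0$ such that if $\psi_t$ has an extension and $|t-t'|<h$, then so does $\psi_{t'}$. Therefore $\psi_1=\psi$ has one.

Next suppose that $\Psi$ is a u.c.p.\ lift of $\theta$ and that $\Psi'$ is a u.c.p.\ extension of $\psi$ to $B$. Let $(e_i)$ be an approximate unit of $J$ that is quasicentral in $D$. The maps
\[
\Phi_i(b)=(1-e_i)^{1/2}\Psi(b)(1-e_i)^{1/2}+e_i^{1/2}\Psi'(b)e_i^{1/2}
\]
are u.c.p.\ lifts of $\theta$. By quasicentrality, $\Phi_i(b)-\Psi(b)-e_i(\Psi'(b)-\Psi(b))\to0$ for all $b\in B$. Since $\Psi'(a)-\Psi(a)\in J$ for $a\in A$, it follows that
\begin{equation}\label{E.patch}
\lim_i\Phi_i(a)=\psi(a)\quad\text{and}\quad
\limsup_i\norm{\Phi_i(b)-\Psi(b)}\leq\norm{\Psi'(b)-\Psi(b)}
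\end{equation}
for all $a\in A$ and $b\in B$.

Let $(G_n)$ be an increasing sequence of finite sets with dense union in $B$, and choose $(F_n,\delta_n)$ for $(G_n,2^{-n})$ as in Definition~\ref{D.open}. We may assume that the sets $F_n$ increase, that their union is dense in $A$, and that $\delta_n\to0$. We construct u.c.p.\ lifts $\Psi_n$ of $\theta$ such that
\[
\norm{\Psi_n(a)-\psi(a)}<\delta_n\ \ (a\in F_n),\qquad
\norm{\Psi_{n+1}(b)-\Psi_n(b)}<2^{-n}\ \ (b\in G_n).
\]
To obtain $\Psi_1$, apply \eqref{E.patch} to any lift of $\theta$ and any extension of $\psi$. Given $\Psi_n$, openness provides an extension $\Psi'$ of $\psi$ that is within $2^{-n}$ of $\Psi_n$ on $G_n$, and \eqref{E.patch} applied to $\Psi_n$ and $\Psi'$ provides $\Psi_{n+1}$. The contractions $\Psi_n$ converge on a dense set, hence pointwise on $B$. Their limit is a u.c.p.\ lift of $\theta$ that extends $\psi$.
\end{proof}

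An increasing chain $(A_\alpha)_{\alpha<\lambda}$ of subalgebras is \emph{continuous} if $A_\beta$ is the closure of $\bigcup_{\alpha<\beta}A_\alpha$ for every limit ordinal $\beta<\lambda$.

\begin{prop}\label{P.chain}
Let $\lambda\leq\omega_1$ be a limit ordinal, and let $(A_\alpha)_{\alpha<\lambda}$ be a continuous chain of separable subalgebras with dense union in $A$. If every $A_\alpha$ has the LP and every inclusion $A_\alpha\subseteq A_{\alpha+1}$ is open, then $A$ has the LP.
\end{prop}

\begin{proof}
Given a u.c.p.\ map $\theta\colon A\to D/J$, we choose by recursion u.c.p.\ lifts $\psi_\alpha$ of $\theta|_{A_\alpha}$, each extending the previous ones. The LP of $A_0$ gives $\psi_0$, and Lemma~\ref{L.relative} handles successor stages. At a limit stage, including the final stage $\lambda$, the union of the earlier maps extends by continuity to a u.c.p.\ lift on the closure of its domain.
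\end{proof}

\section{Nonseparable \cstar-algebras}\label{S.nonsep}

Here we prove clauses (2) and (3) of Theorem~\ref{T.main}. Both rest on the observation that a nonseparable algebra with the LP contains many elements whose images under a u.c.p.\ map can be prescribed independently. A \emph{symmetry} is a self-adjoint unitary.

We use the $\Delta$-system lemma (see \cite{Kunen}). It states that if $\kappa$ is a regular uncountable cardinal and $F_\alpha$, for $\alpha<\kappa$, are finite sets, then there are a set $R$ and a set $I\subseteq\kappa$ of cardinality $\kappa$ such that $F_\alpha\cap F_\beta=R$ for all distinct $\alpha,\beta\in I$.

\begin{lem}\label{L.independent}
Let $\kappa$ be a regular uncountable cardinal, and assume that $A$ has the LP and density character at least $\kappa$. For every $\e>0$ there are $a_\alpha\in\Lambda_A$, for $\alpha<\kappa$, with the following property. For every \cstar-algebra $D$ and every family of symmetries $(w_\alpha)_{\alpha<\kappa}$ in $D$ there is a u.c.p.\ map $\Phi\colon A\to D$ such that $\norm{\Phi(a_\alpha)-w_\alpha}<\e$ for all $\alpha$.
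\end{lem}

\begin{proof}
Fix a retraction $r$ for $A$. By recursion on $\alpha<\kappa$ we choose $a_\alpha\in\Lambda_A$, states $\phi_\alpha^+$ and $\phi_\alpha^-$, and a modulus $(F_\alpha,\eta_\alpha)$ for $(a_\alpha,\e/2)$.

At stage $\alpha$ let $V_\alpha$ be the closed real span of $\{1\}\cup\bigcup_{\beta<\alpha}F_\beta$. Its density character is less than $\kappa$, so some hermitian functional $f$ of norm $1$ on $A$ vanishes on $V_\alpha$. Choose $a_\alpha\in\Lambda_A$ with $f(a_\alpha)>1-\e/4$. Since $f(1)=0$, the Jordan decomposition has the form $f=\frac12(\phi_\alpha^+-\phi_\alpha^-)$ for two states. These states agree on $V_\alpha$, and
\begin{equation}\label{E.signs}
\phi_\alpha^+(a_\alpha)>1-\e/2,\qquad \phi_\alpha^-(a_\alpha)<-1+\e/2.
\end{equation}
Let $(F_\alpha,\eta_\alpha)$ be any modulus for $(a_\alpha,\e/2)$. This completes the recursion.

We now thin out the index set, keeping its cardinality equal to $\kappa$. We may assume that $\eta_\alpha\geq\eta$ for a fixed $\eta>0$, and that $F_\alpha\cap F_\beta=R$ for a fixed set $R$ and all $\alpha\neq\beta$. After discarding the least index we have $R\subseteq V_\alpha$, so that $\phi_\alpha^+$ and $\phi_\alpha^-$ agree on $R$. Since $[-1,1]^R$ is compact, we may also assume that there is $\chi\in[-1,1]^R$ with $|\phi_\alpha^\pm(b)-\chi(b)|<\eta$ for all $\alpha$ and all $b\in R$. Re-index the remaining family by $\kappa$.

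Given symmetries $w_\alpha\in D$, define u.c.p.\ maps $\psi_\alpha\colon A\to D$ by
\[
\psi_\alpha(a)=\phi_\alpha^+(a)\frac{1+w_\alpha}2+\phi_\alpha^-(a)\frac{1-w_\alpha}2.
\]
By \eqref{E.signs} we have $\norm{\psi_\alpha(a_\alpha)-w_\alpha}<\e/2$. The sets $F_\alpha\setminus R$ are pairwise disjoint, so we can define an assignment by
\[
x(b)=\begin{cases}
\psi_\alpha(b)&\text{if }b\in F_\alpha\setminus R,\\
\chi(b)1&\text{if }b\in R,\\
0&\text{otherwise.}
\end{cases}
\]
Then $\norm{x(b)-\psi_\alpha(b)}<\eta$ for all $b\in F_\alpha$. As $r(\psi_\alpha)=\psi_\alpha$, the map $\Phi=r(x)$ satisfies $\norm{\Phi(a_\alpha)-\psi_\alpha(a_\alpha)}<\e/2$, and it is as required.
\end{proof}

Any two signs can be made opposite, but three signs cannot be pairwise opposite. Above $\aleph_1$ a retraction is unable to tell these two situations apart.

\begin{thm}\label{T.density}
A \cstar-algebra with the LP has density character at most $\aleph_1$.
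\end{thm}

\begin{proof}
Suppose that $A$ has the LP and density character at least $\aleph_2$, and fix a retraction $r$. Let $X=\{-1,1\}^{\omega_2}$, let $\mu$ be its Haar probability measure, and let $w_\alpha\in C(X)$ be the coordinate functions. Lemma~\ref{L.independent} provides $a_\alpha\in\Lambda_A$ and a u.c.p.\ map $\Phi\colon A\to C(X)$ such that $\norm{\Phi(a_\alpha)-w_\alpha}<1/128$ for all $\alpha<\omega_2$.

For a two-element set $p=\{\alpha,\beta\}\subseteq\omega_2$ put $c_p=\frac12(a_\alpha a_\beta+a_\beta a_\alpha)$ and
\[
\psi_p(a)=\int_X\Phi(a)(1-w_\alpha w_\beta)\,d\mu\qquad(a\in A).
\]
The function $1-w_\alpha w_\beta$ is a probability density, so $\psi_p$ is a state. We claim that
\begin{equation}\label{E.anti}
\psi_p(c_p)\leq-3/4.
\end{equation}
Fix $\sigma\in X$ and let $\xi$ be the GNS vector of the state $a\mapsto\Phi(a)(\sigma)$. For every index $\nu$ we have
\[
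\norm{a_\nu\xi-\sigma_\nu\xi}^2\leq2-2\sigma_\nu\Phi(a_\nu)(\sigma)<1/64.
\]
Hence $\Phi(c_p)(\sigma)=\operatorname{Re}\langle a_\alpha\xi,a_\beta\xi\rangle\leq\sigma_\alpha\sigma_\beta+1/4$. The density $1-w_\alpha w_\beta$ vanishes unless $\sigma_\alpha\sigma_\beta=-1$, and \eqref{E.anti} follows.

Let $(F_p,\eta_p)$ be a modulus for $(c_p,1/4)$. By the Stone--Weierstrass theorem there is a finite set $S(p)\subseteq\omega_2$ such that, for every $b\in F_p$, the function $\Phi(b)$ is at distance less than $\eta_p$ from a continuous function that depends only on the coordinates in $S(p)$.

There are distinct $\alpha,\beta,\gamma$ such that
\begin{equation}\label{E.free}
\gamma\notin S(\{\alpha,\beta\}),\qquad\beta\notin S(\{\alpha,\gamma\}),\qquad\alpha\notin S(\{\beta,\gamma\}).
\end{equation}
This is a case of Kuratowski's free set theorem \cite{Kur}, and we recall the argument. First choose $\gamma\in\omega_2\setminus\omega_1$ outside all $S(p)$ with $p\subseteq\omega_1$. Then choose $\beta\in\omega_1\setminus\omega$ outside all $S(\{n,\gamma\})$ with $n<\omega$. Finally choose $\alpha<\omega$ outside $S(\{\beta,\gamma\})$.

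For $b\in\Lambda_A$ let
\[
x_0(b)=\int_X\Phi(b)(1-w_\alpha w_\beta-w_\alpha w_\gamma-w_\beta w_\gamma)\,d\mu,
\]
and let $x(b)$ be the point of $[-1,1]$ nearest to $x_0(b)$. Then $x$ is a $\bbC$-valued assignment, and $\psi=r(x)$ is a state of $A$.

Consider $p=\{\alpha,\beta\}$ and $b\in F_p$. By \eqref{E.free} there is $g\in C(X)$ that does not depend on the coordinate $\gamma$ and satisfies $\norm{\Phi(b)-g}<\eta_p$. We have $\int g\,w_\gamma(w_\alpha+w_\beta)\,d\mu=0$ and $\int|w_\alpha+w_\beta|\,d\mu=1$. Since $\psi_p(b)\in[-1,1]$,
\[
|x(b)-\psi_p(b)|\leq|x_0(b)-\psi_p(b)|=\left|\int_X(\Phi(b)-g)\,w_\gamma(w_\alpha+w_\beta)\,d\mu\right|<\eta_p.
\]
Therefore $|\psi(c_p)-\psi_p(c_p)|<1/4$, and \eqref{E.anti} gives $\psi(c_p)<-1/2$. By symmetry the same holds for the other two pairs in $\{\alpha,\beta,\gamma\}$. Thus
\[
0\leq\psi\big((a_\alpha+a_\beta+a_\gamma)^2\big)\leq3+2\,\psi\big(c_{\{\alpha,\beta\}}+c_{\{\alpha,\gamma\}}+c_{\{\beta,\gamma\}}\big)<0,
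\]
which is absurd.
\end{proof}

\subsection{Exact \cstar-algebras}
So far we have used only commuting symmetries. Noncommuting ones give an obstruction that is present already at $\aleph_1$.

We need two facts about the left regular representation $\lambda$ of $\bbF_n$, with free generators $g_1,\dots,g_n$. The first is the theorem of Haagerup and Thorbj{\o}rnsen \cite[Theorem~B]{HT}, by which $\cst_r(\bbF_n)$ embeds unitally into $\prod_kM_k(\bbC)/\bigoplus_kM_k(\bbC)$. The second is the well-known estimate
\begin{equation}\label{E.regular}
\Big\|\sum_{i=1}^na_i\otimes\lambda(g_i)\Big\|\leq2\sqrt n
\end{equation}
for contractions $a_i$ in any \cstar-algebra. To see it, let $e_i$ and $f_i$ be the projections onto the spans of the reduced words beginning with $g_i$ and $g_i^{-1}$, respectively. Then $\lambda(g_i)=e_i\lambda(g_i)+\lambda(g_i)f_i$. Since the $e_i$ are pairwise orthogonal, and so are the $f_i$, each of the two resulting sums has norm at most $\sqrt n$.

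\begin{thm}\label{T.exact}
A nonseparable \cstar-algebra with the LP is not exact.
\end{thm}

\begin{proof}
Let $A$ be nonseparable with the LP. Apply Lemma~\ref{L.independent} with $\kappa=\aleph_1$ and $\e=1/2$, and keep $n=25$ of the resulting elements, say $a_1,\dots,a_n$.

Let $u_1,\dots,u_n\in M_k(\bbC)$ be unitaries. The matrices $w_i=\left(\begin{smallmatrix}0&u_i\\u_i^*&0\end{smallmatrix}\right)$ and their complex conjugates $\overline{w}_i$ are symmetries, so there is a u.c.p.\ map $\Phi\colon A\to M_{2k}(\bbC)$ with $\norm{\Phi(a_i)-\overline{w}_i}<1/2$ for all $i$. The operators $\overline{w}_i\otimes w_i$ have a common fixed unit vector. As the $a_i$ are self-adjoint, we obtain
\begin{equation}\label{E.lower}
\Big\|\sum_ia_i\otimes u_i\Big\|=\Big\|\sum_ia_i\otimes w_i\Big\|\geq\Big\|\sum_i\Phi(a_i)\otimes w_i\Big\|\geq\frac n2.
\end{equation}

Write $M=\prod_kM_k(\bbC)$ and $I=\bigoplus_kM_k(\bbC)$. Embed $\cst_r(\bbF_n)$ into $M/I$, and lift each $\lambda(g_i)$ to a sequence of unitary matrices $(u_i^{(k)})_k$. If $A$ were exact, then $(A\otimes M)/(A\otimes I)=A\otimes(M/I)$, and \eqref{E.regular} would give
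\[
\limsup_k\Big\|\sum_ia_i\otimes u_i^{(k)}\Big\|=\Big\|\sum_ia_i\otimes\lambda(g_i)\Big\|\leq2\sqrt n=10.
\]
This contradicts \eqref{E.lower}, since $n/2>10$.
\end{proof}

\section{Free products}\label{S.free}

We turn to the positive results. The main step is to show that adjoining a free factor is an open inclusion. The isometries in the following proof are built from a quasicentral approximate unit, an idea that goes back to Arveson's proof of Voiculescu's theorem \cite{Arv}.

\begin{prop}\label{P.open}
If $A$ and $C$ are separable, then the inclusion $A\subseteq A*C$ is open.
\end{prop}

\begin{proof}
Write $B=A*C$, and fix a finite $G\subseteq B$ and $\e>0$. Products of contractions from $A$ and $C$ span a dense subspace of $B$, and u.c.p.\ maps are contractive. We may therefore assume that for some $k$ every element of $G$ has the form $a_1c_1\cdots a_kc_k$, with contractions $a_j\in A$ and $c_j\in C$. Let $S\subseteq A$ be the finite set of all $a_j$ that occur, and let $\gamma=\e/(k+2)$.

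Suppose that no pair $(F,\delta)$ is as in Definition~\ref{D.open}. Since $A$ is separable, there are \cstar-algebras $D_n$ and u.c.p.\ maps $\Psi_n\colon B\to D_n$ and $\psi_n\colon A\to D_n$ such that
\begin{equation}\label{E.close}
\lim_n\norm{\Psi_n(a)-\psi_n(a)}=0\qquad(a\in A),
\end{equation}
while no u.c.p.\ extension of $\psi_n$ to $B$ is within $\e$ of $\Psi_n$ on $G$. We will construct such an extension for all large $n$.

For a Hilbert module $E$ let $\cL(E)$ be the algebra of its adjointable operators. The Stinespring construction for Hilbert modules (\cite[Chapter~5]{Lance}) gives Hilbert $D_n$-modules $H_n$ and $K_n$, vectors $\xi_n\in H_n$ and $\zeta_n\in K_n$, and $^*$-homomorphisms $\pi_n\colon B\to\cL(H_n)$ and $\sigma_n\colon A\to\cL(K_n)$ such that
\[
\Psi_n(b)=\langle\xi_n,\pi_n(b)\xi_n\rangle,\qquad\psi_n(a)=\langle\zeta_n,\sigma_n(a)\zeta_n\rangle.
\]
We view $\xi_n$ and $\zeta_n$ as elements of $K_n\oplus H_n$, on which $A$ acts by $\rho_n=\sigma_n\oplus\pi_n|_A$.

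\begin{claim}\label{c.isometry}
For all large $n$ there is an adjointable isometry $T_n\colon H_n\to K_n\oplus H_n$ such that
\[
\norm{T_n\xi_n-\zeta_n}<\gamma\qquad\text{and}\qquad\norm{\rho_n(a)T_n-T_n\pi_n(a)}<\gamma\quad(a\in S).
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{c.isometry}]
Let $P_n\in\cL(K_n\oplus H_n)$ be the projection onto $H_n$, and define $p_n,v_n\in\cL(K_n\oplus H_n)$ by
\[
p_n\eta=\xi_n\langle\xi_n,\eta\rangle,\qquad v_n\eta=\zeta_n\langle\xi_n,\eta\rangle.
\]
We work in the quotient
\[
\textstyle\cM=\prod_n\cL(K_n\oplus H_n)\big/\bigoplus_n\cL(K_n\oplus H_n),
\]
and we write $P$, $p$, $v$ and $\rho(a)$ for the classes of the corresponding sequences. Then $p\leq P$ is a projection, $v=(1-P)vp$, and $P$ commutes with the algebra $\cE$ generated by $\rho(A)$ and $p$. The operator $v_n^*\rho_n(a)v_n-p_n\rho_n(a)p_n$ sends $\eta$ to $\xi_n(\psi_n(a)-\Psi_n(a))\langle\xi_n,\eta\rangle$. Hence \eqref{E.close} implies
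\begin{equation}\label{E.same}
v^*\rho(a)v=p\rho(a)p\qquad(a\in A).
\end{equation}

Let $\cI$ be the closed linear span of the elements $\rho(a)py$, with $a\in A$ and $y\in\cE$. It is a right ideal of $\cE$ that is invariant under left multiplication by $\rho(A)$ and by $p$. It is therefore a two-sided ideal, and $x=xP$ for all $x\in\cI$. For finite sums put
\[
\Gamma\Big(\sum_i\rho(a_i)py_i\Big)=\sum_i\rho(a_i)vy_i.
\]
By \eqref{E.same}, the sum $x$ on the left and the sum $x'$ on the right satisfy $x^*x=x'^*x'$. Thus $\Gamma$ is well defined and extends to a linear isometry $\Gamma\colon\cI\to\cM$. We have $\Gamma(p)=v$ and, for $x\in\cI$, $y\in\cE$ and $a\in A$,
\[
\Gamma(x)^*\Gamma(x)=x^*x,\qquad\Gamma(\rho(a)xy)=\rho(a)\Gamma(x)y,\qquad\Gamma(x)=(1-P)\Gamma(x)P.
\]

Since $\cI$ has an approximate unit that is quasicentral in $\cE$, there is a positive contraction $e\in\cI$ such that, for all $a\in S$,
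\begin{align*}
\|[\rho(a),e^{1/2}]\|+\|[\rho(a),(1-e)^{1/2}]\|&<\gamma,\\
\|e^{1/2}p-p\|+\|(1-e)^{1/2}p\|&<\gamma.
\end{align*}
Define
\[
T=\Gamma(e^{1/2})+(1-e)^{1/2}P.
\]
Then $T=TP$. The two summands are fixed by left multiplication by $1-P$ and by $P$, respectively, so that $T^*T=e+(1-e)P=P$. Moreover,
\begin{align*}
[\rho(a),T]&=\Gamma([\rho(a),e^{1/2}])+[\rho(a),(1-e)^{1/2}]P,\\
Tp-v&=\Gamma(e^{1/2}p-p)+(1-e)^{1/2}p,
\end{align*}
and hence $\norm{Tp-v}<\gamma$ and $\norm{[\rho(a),T]}<\gamma$ for $a\in S$.

Lift $T$ to a sequence $(T_n)$ with $T_n=T_nP_n$, and regard $T_n$ as an operator from $H_n$ to $K_n\oplus H_n$. Then $\norm{T_n^*T_n-1_{H_n}}\to0$. For large $n$ we may replace $T_n$ by the isometry $T_n(T_n^*T_n)^{-1/2}$ without changing $T$. As $(T_np_n-v_n)\xi_n=T_n\xi_n-\zeta_n$, the required inequalities hold for all large $n$.
\end{proof}

Fix $n$ as in the claim and drop it from the notation. The isometry $T$ is adjointable, so $K\oplus H=TH\oplus W$, where $W$ is the range of $1-TT^*$. Let
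\[
E=K\oplus H\oplus(W\otimes\ell^2)=TH\oplus W\oplus(W\otimes\ell^2),
\]
where $W\otimes\ell^2$ is the direct sum of countably many copies of $W$. Since $A$ and $C$ are separable, each of them has a unital representation on $\ell^2$, and hence on $W\otimes\ell^2$.

Let $A$ act on $E$ by $\rho$ on $K\oplus H$ and by such a representation on $W\otimes\ell^2$. Let $C$ act by $c\mapsto T\pi(c)T^*$ on $TH$ and by such a representation on $W\oplus(W\otimes\ell^2)\cong W\otimes\ell^2$. These two actions determine a $^*$-homomorphism $\pi'\colon B\to\cL(E)$, and
\[
\Psi'(b)=\langle\zeta,\pi'(b)\zeta\rangle
\]
is a u.c.p.\ extension of $\psi$.

For $c\in C$ we have $\pi'(c)T=T\pi(c)$, and for $a\in S$ we have $\norm{\pi'(a)T-T\pi(a)}<\gamma$. Therefore $\norm{\pi'(b)T-T\pi(b)}\leq k\gamma$ for $b\in G$. Since $\Psi(b)=\langle T\xi,T\pi(b)\xi\rangle$, it follows that
\[
\norm{\Psi'(b)-\Psi(b)}\leq2\norm{\zeta-T\xi}+k\gamma<\e\qquad(b\in G).
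\]
This contradicts the choice of $\psi$ and $\Psi$.
\end{proof}

Boca proved that the free product of two separable \cstar-algebras with the LP has the LP (\cite{Boca}, see also \cite[\S 4]{ES}). We can now say exactly how far this extends. Recall that for $I_0\subseteq I$ the free product of the algebras $C_i$, $i\in I_0$, is a subalgebra of the free product over $I$, and that it is the range of a conditional expectation. Indeed, one can map $B_0*B_1$ onto $B_0\otimes B_1$ and then apply a state of $B_1$. Also, the LP passes to the range of a conditional expectation: compose a given map with the expectation, lift, and restrict.

\begin{thm}\label{T.free}
Let $C_i$, for $i\in I$, be separable \cstar-algebras different from $\bbC$. Their free product has the LP if and only if every $C_i$ has the LP and $|I|\leq\aleph_1$.
\end{thm}

\begin{proof}
Assume that the free product has the LP. By the preceding remarks so does every $C_i$. Choose $a_i\in\Lambda_{C_i}$ whose spectrum contains $1$ and $-1$. For $i\neq j$ the element $a_i-a_j$ has norm $2$, as one sees in $C_i\otimes C_j$. The density character of the free product is therefore at least $|I|$, and $|I|\leq\aleph_1$ by Theorem~\ref{T.density}.

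Conversely, assume that $I$ is an ordinal $\lambda\leq\omega_1$ and that every $C_i$ has the LP. For $\alpha\leq\lambda$ let $B_\alpha$ be the free product of the $C_i$ with $i<\alpha$, where $B_0=\bbC$. These algebras form a continuous chain, and $B_\alpha$ is separable for $\alpha<\omega_1$. By Proposition~\ref{P.open} each inclusion $B_\alpha\subseteq B_{\alpha+1}=B_\alpha*C_\alpha$ is open. It follows by induction on $\alpha\leq\lambda$ that $B_\alpha$ has the LP, using Boca's theorem at successor stages and Proposition~\ref{P.chain} at limit stages.
\end{proof}

\begin{cor}\label{C.free}
The algebra $\cst(\bbF_\kappa)$ has the LP if and only if $\kappa\leq\aleph_1$.
\end{cor}

\begin{proof}
It is the free product of $\kappa$ copies of $C(\bbT)$, which has the LP by the Choi--Effros theorem.
\end{proof}

\section{Separable subalgebras and the Continuum Hypothesis}\label{S.char}

The sufficient condition in Proposition~\ref{P.chain} is also necessary. The LP of an arbitrary \cstar-algebra is thus reduced to properties of separable algebras and of their inclusions.

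\begin{thm}\label{T.char}
For a \cstar-algebra $A$ the following are equivalent.
\begin{enumerate}
\item $A$ has the LP.
\item $A$ is the union of a continuous chain $(A_\alpha)_{\alpha<\omega_1}$ of separable subalgebras such that every $A_\alpha$ has the LP and every inclusion $A_\alpha\subseteq A_{\alpha+1}$ is open.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition~\ref{P.chain} shows that (2) implies (1). Assume (1) and fix a retraction $r$. For $a\in A$ and $n\geq1$ fix a modulus for $(a,1/n)$, and denote its finite set by $F(a,n)$. Call a separable subalgebra $B\subseteq A$ \emph{$r$-closed} if the set of $a\in B$ with $\bigcup_nF(a,n)\subseteq B$ is dense in $B$.

A closing-off argument in $\omega$ steps shows that every separable subset of $A$ is included in an $r$-closed subalgebra. The closure of the union of a countable chain of $r$-closed subalgebras is again $r$-closed. By Theorem~\ref{T.density}, $A$ has a dense subset of cardinality at most $\aleph_1$. Hence there is a continuous chain $(A_\alpha)_{\alpha<\omega_1}$ of $r$-closed subalgebras with dense union. This union is closed because $\omega_1$ has uncountable cofinality, so it is equal to $A$.

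\begin{claim}\label{c.closed}
Suppose that $B$ is $r$-closed, $\psi\colon B\to D$ is u.c.p., and $x$ is a $D$-valued assignment on $A$ that agrees with $\psi$ on $\Lambda_B$. Then $r(x)$ extends $\psi$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c.closed}]
By Proposition~\ref{P.test}(b) we may assume that $D=\cB(H)$ for a Hilbert space $H$. Arveson's extension theorem then gives a u.c.p.\ extension $\tilde\psi\colon A\to D$ of $\psi$. The assignments $x$ and $\tilde\psi$ agree on $\Lambda_B$. Hence $r(x)(a)=r(\tilde\psi)(a)=\psi(a)$ whenever $a\in B$ and $\bigcup_nF(a,n)\subseteq B$, and such elements are dense in $B$.
\end{proof}

In particular every u.c.p.\ map defined on $A_\alpha$ extends to a u.c.p.\ map on $A$ with the same codomain. It follows that $A_\alpha$ inherits the LP from $A$.

It remains to check that $A_\alpha\subseteq A_{\alpha+1}$ is open. Fix a finite $G\subseteq A_{\alpha+1}$ and $\e>0$, and let $(F_b,\eta_b)$ be a modulus for $(b,\e)$ for each $b\in G$. Put $F=A_\alpha\cap\bigcup_{b\in G}F_b$, and choose $\delta>0$ below all $\eta_b$. Suppose that $\Psi\colon A_{\alpha+1}\to D$ and $\psi\colon A_\alpha\to D$ are u.c.p.\ and within $\delta$ of each other on $F$. Extend $\Psi$ to a u.c.p.\ map $\tilde\Psi\colon A\to D$. Let $x$ be the assignment that is equal to $\psi$ on $\Lambda_{A_\alpha}$ and to $\tilde\Psi$ elsewhere. By the claim, $r(x)$ extends $\psi$. For $b\in G$ the assignments $x$ and $\tilde\Psi$ are within $\eta_b$ of each other on $F_b$, and so $\norm{r(x)(b)-\Psi(b)}<\e$. The restriction of $r(x)$ to $A_{\alpha+1}$ is the required extension.
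\end{proof}

Every \cstar-algebra is a quotient of some $\cst(\bbF_\kappa)$, and this is a standard way to reduce a problem to an algebra with good lifting behaviour. Whether the global lifting property is available in such a reduction can depend on the axioms of set theory.

\begin{cor}\label{C.CH}
A \cstar-algebra is a quotient of a \cstar-algebra with the LP if and only if its density character is at most $\aleph_1$. Consequently, each of the following is equivalent to the Continuum Hypothesis.
\begin{enumerate}
\item $\cst(\bbF_{2^{\aleph_0}})$ has the LP.
\item $\cB(\ell^2)$ is a quotient of a \cstar-algebra with the LP.
\end{enumerate}
\end{cor}

\begin{proof}
An algebra of density character at most $\aleph_1$ is generated by at most $\aleph_1$ unitaries, so it is a quotient of $\cst(\bbF_{\aleph_1})$. The first assertion now follows from Corollary~\ref{C.free} and Theorem~\ref{T.density}. The two equivalences follow from Corollary~\ref{C.free} and from the fact that $\cB(\ell^2)$ has density character $2^{\aleph_0}$.
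\end{proof}

For discrete groups we obtain the following strengthening of Gould's theorem \cite{Gould}.

\begin{cor}
If $\cst(G)$ has the LP, then $|G|\leq\aleph_1$ and every amenable subgroup of $G$ is countable.
\end{cor}

\begin{proof}
For infinite $G$ the density character of $\cst(G)$ is $|G|$, so Theorem~\ref{T.density} gives the first assertion. If $G_0\leq G$, then $\cst(G_0)$ is the range of a conditional expectation on $\cst(G)$ and therefore has the LP. If $G_0$ is amenable, then $\cst(G_0)$ is nuclear, and Theorem~\ref{T.exact} implies that it is separable.
\end{proof}

There are nonfree groups of cardinality $\aleph_1$ all of whose countable subgroups are free. For such a group, Kirchberg's theorem provides a chain of separable subalgebras with the LP, and by Theorem~\ref{T.char} the only remaining issue is the openness of the inclusions.

\begin{q}
Suppose that every countable subgroup of $G$ is free and that $\cst(G)$ has the LP. Must $G$ be free?
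\end{q}

\end{document}
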